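\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\def\leq{\leqslant}
\def\geq{\geqslant}
\newcommand\C{\mathbb C}
\newcommand\PP{\mathbb P}
\newcommand\Oc{\mathcal O}
\newcommand\Tc{\mathcal T}
\newcommand\Fc{\mathcal F}
\newcommand\Gc{\mathcal G}
\newcommand\af{\mathfrak a}
\newcommand\bfr{\mathfrak b}
\newcommand\dd{\mathrm d}
\DeclareMathOperator\Hess{Hess}
\DeclareMathOperator\divi{div}

\title{Degree and multiplicities of rational hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A rational plane curve of any degree may have only nodes, whereas a rational cuspidal curve of degree $d$ has a point of multiplicity greater than $d/3$. We show that in higher dimension the second behavior is the rule. A hypersurface of degree $d$ in $\PP^n$, $n\geq 3$, with isolated singularities of multiplicity at most $m$, where $m\geq 2$, is of general type as soon as $d>2(n^2+n+2)(m-1)$. A normal rational surface in $\PP^3$ satisfies $d\leq 16(m-1)$. The proof rests on a new upper bound for the geometric genus of an isolated singularity, obtained by reduction modulo $p$. As an application, we prove that the dual of a hypersurface with isolated singularities, other than a cone, has degree at least $c_nd^n/m$, and that this order of magnitude is optimal.
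\end{abstract}

\maketitle

\section{Introduction}

A rational hypersurface of large degree has to be very singular, and it is an old problem to say what this means for its singular points. For a rational plane curve of degree $d$, the genus formula fixes the sum of the $\delta$-invariants, and it follows that the dual curve has degree at most $2(d-1)$; see Bus\'e, Dimca and Sticlaru \cite[\S 3]{BDS}. Each singular point can nevertheless be as simple as a node. Strong restrictions appear for rational \emph{cuspidal} curves. Such a curve is free or nearly free, as conjectured by Dimca and Sticlaru \cite[Conjecture 2.13]{BDS} and recently proved by Zhang \cite{Zh}. Moreover, its degree is controlled by its largest multiplicity $m$: Matsuoka and Sakai proved that $d<3m$ \cite{MS}, and Orevkov found the best asymptotic constant \cite{Or}.

In this paper we consider hypersurfaces $V\subset\PP^n$, $n\geq 3$, with arbitrary isolated singularities. Our main result is that an inequality of Matsuoka--Sakai type holds in all these dimensions, and that it requires no analogue of the cuspidal hypothesis. Let $m\geq 2$ be an upper bound for the multiplicities of the points of $V$. If $V$ is rational, or more generally if a resolution of $V$ has geometric genus zero, then
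$$d\leq 2(n^2-n+2)(m-1).$$
If $V$ is only assumed not to be of general type, then $d\leq 2(n^2+n+2)(m-1)$. No bound of this kind exists for $n=2$. Nor does it exist without a hypothesis on the singular locus, since the general projections of the Veronese surfaces to $\PP^3$ have multiplicities at most $3$. We also prove that the dual variety of $V$ has degree at least $c_nd^n/m$, unless $V$ is a cone. In particular, the least possible degree of this dual variety is of order $d^{n-1}$. Here again plane curves behave differently, since the dual of a curve of degree $d$ may have degree close to $\sqrt d$.

For ordinary multiple points the degree bound follows from adjunction; see for instance \cite{EPS} for surfaces with ordinary triple points. The difficulty is that a point of small multiplicity may have a very large geometric genus $p_g$. This invariant is usually compared with the Milnor number $\mu$, following Durfee \cite{Du}; see \cite{KN} for surfaces. The recent preprint \cite{Yau} proves, for $n\geq 4$, Yau's refinement of the inequality $n!\,p_g\leq\mu$. The correction term in that refinement depends on the multiplicity alone, so it is negligible when $\mu$ is large. What we need is a saving proportional to $\mu/m$, such as Tomari's inequality $8p_g<\mu$ for double points of surfaces \cite{To}. We prove that every isolated hypersurface singularity of multiplicity $m$ in $\C^n$, $n\geq 3$, satisfies
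$$n!\,p_g\leq\Bigl(1-\frac{1}{4(m-1)}\Bigr)(\mu+\mu'),$$
where $\mu'$ is the Milnor number of a general hyperplane section. On the global side, the closest results that we know are those of Huh \cite{Huh} and of Siersma, Steenbrink and Tib\u ar \cite{SST}, who bound the multiplicities and the degree in terms of the polar degree.

\medskip

The paper is organized as follows. Section \ref{sec:prelim} collects known facts on adjoint ideals and polar varieties. In Section \ref{sec:polar} we show that, along the polar curve of a singularity, the second derivative of the equation vanishes less than the first ones, by a factor which depends only on the multiplicity; see Theorem \ref{thm:polar}.

In Section \ref{sec:frob} we bound the geometric genus in terms of these two orders of vanishing, which gives the local inequality above (Theorem \ref{thm:local}). We compute a colength through Frobenius powers, as in Hilbert--Kunz theory, and we use the known compatibility of the adjoint ideal with the Cartier operator \cite{Fe,Ta}.

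The global results are proved in Section \ref{sec:global}: the degree bound in Theorem \ref{thm:main} and Corollary \ref{cor:main}, and the bound for the dual variety in Theorem \ref{thm:class}. The latter also uses an inequality of Miyaoka \cite{Mi}. Examples show that the dependence on $d$ and $m$ is optimal. We do not determine the best constants.

\section{Preliminaries on hypersurfaces with isolated singularities}\label{sec:prelim}

This section fixes the notation and contains no new result. We assume throughout that $n\geq 3$. A hypersurface with isolated singularities in $\C^n$ or $\PP^n$ is then normal.

\subsection{Local invariants}
Let $X:f=0$ be a hypersurface in $\C^n$ with an isolated singular point at the origin, of multiplicity $m\geq 2$. By finite determinacy we may take $f$ to be a polynomial. We work in an affine neighborhood $A$ of the origin containing no other singular point, and we denote by $\Oc$ the local ring of $A$ at the origin. We write $f_i=\partial_if$ and $f_{11}=\partial_1^2f$.

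Let $\pi:Y\to A$ be an embedded resolution which is an isomorphism outside the origin, and let $\tilde X$ be the strict transform of $X$. The \emph{geometric genus} of the singularity is $p_g=\dim\omega_X/\pi_*\omega_{\tilde X}$. The \emph{adjoint ideal} $\af$ is defined by
\begin{equation}\label{eq:adj}
\pi_*\omega_Y(\tilde X)=\af\cdot\frac{\dd x}{f},\qquad \dd x=\dd x_1\wedge\dots\wedge \dd x_n.
\end{equation}

\begin{prop}\label{prop:adj}
The residue map sends $\af\cdot\dd x/f$ onto $\pi_*\omega_{\tilde X}$, with kernel $\omega_A$. The ideal $\af$ contains $f,f_1,\dots,f_n$, and $\dim\Oc/\af=p_g$.
\end{prop}

\begin{proof}
For the first claim see \cite[\S 9.3.E]{Laz}. The others follow from it, because the residue of $f_i\,\dd x/f$ is the restriction of a constant $(n-1)$-form.
\end{proof}

Let $\hat X\to X$ be a resolution, again an isomorphism outside the origin, on which the ideal $(f_1,\dots,f_n)$ and the maximal ideal generate invertible sheaves $\Oc_{\hat X}(-E)$ and $\Oc_{\hat X}(-Z)$. For general linear coordinates, the \emph{polar curve} and the \emph{polar surface} are
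$$\Gamma:\ f=f_1=\dots=f_{n-2}=0,\qquad \Sigma:\ f=f_2=\dots=f_{n-2}=0,$$
with $\Sigma=X$ when $n=3$. Regarded as sections of $\Oc_{\hat X}(-E)$, the $f_i$ have no common zero. By Bertini's theorem, the same equations therefore define a smooth curve $\hat\Gamma$ and a smooth surface $\hat\Sigma$ in $\hat X$, which are the strict transforms of $\Gamma$ and $\Sigma$. In particular the complete intersection $\Gamma$ is reduced, and $\Sigma$ is normal.

We denote by $\mu^{(i)}$ the Milnor number of the restriction of $f$ to a general $i$-dimensional linear subspace, with $\mu^{(0)}=1$. We set $\mu=\mu^{(n)}$ and $\mu'=\mu^{(n-1)}$.

\begin{prop}\label{prop:teissier}
For general linear coordinates, the following hold.
\begin{itemize}
\item[i)] $\dim\Oc/(f,f_1,\dots,f_{n-1})=\mu+\mu'$.
\item[ii)] $Z\cdot\hat\Gamma=\mu^{(n-1)}+\mu^{(n-2)}$ and $-Z^2\cdot\hat\Sigma=\mu^{(n-2)}+\mu^{(n-3)}$.
\item[iii)] $\mu^{(i)}\geq(m-1)\mu^{(i-1)}$ for $1\leq i\leq n$.
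\end{itemize}
\end{prop}

\begin{proof}
See \cite[Chapter II]{Te1} for i) and \cite{Te2} for iii). The numbers in ii) are the multiplicities of $\Gamma$ and $\Sigma$, so ii) is i) applied to general linear sections of $X$.
\end{proof}

\subsection{Global invariants}
Let $V:F=0$ be a hypersurface of degree $d\geq 2$ in $\PP^n$ with at most isolated singularities, and set $e=d-1$. The invariants of a singular point $P$ are denoted by $p_g(P)$, $\mu_P$, $\mu'_P$, and so on. Let $\hat V\to V$ be a resolution as above, with divisors $E$ and $Z=\sum_PZ_P$. We denote by $K$ its canonical class and by $H$ the pull-back of the hyperplane class, and we set $p_g(V)=h^0(\hat V,K)$.

By Proposition \ref{prop:adj}, a nonzero form of degree $d-n-1-j$ lying in all the adjoint ideals gives a nonzero section of $K-jH$. Hence
\begin{equation}\label{eq:count}
h^0(\hat V,K-jH)\geq\binom{d-1-j}{n}-\sum_Pp_g(P)\qquad\text{for } j=0,1.
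\end{equation}

The Gauss map of $V$ is a morphism on $\hat V$, given by sections of $H^\vee=eH-E$. The \emph{class} of $V$ is $d^\vee=(H^\vee)^{n-1}\geq 0$. When it is positive, the dual variety of $V$ is a hypersurface of degree $d^\vee$. The \emph{polar degree} $d_\nabla$ is the degree of the rational self-map of $\PP^n$ given by the partial derivatives of $F$.

\begin{prop}\label{prop:global}
With $U=\PP^n\setminus V$, the following hold.
\begin{itemize}
\item[i)] $d^\vee=de^{n-1}-\sum_P(\mu_P+\mu'_P)$.
\item[ii)] $d_\nabla=e^n-\sum_P\mu_P$.
\item[iii)] $p_g(V)\leq b_n(U)\leq d_\nabla$, and $b_n(U)=b_{n-1}(V)-b_{n-1}(\PP^n)$.
\end{itemize}
\end{prop}

\begin{proof}
Claim i) is the Pl\"ucker--Teissier formula \cite{Lau}, and ii) is in \cite{DP}. By \cite[Theorem 1]{DP}, $U$ is obtained up to homotopy from a general hyperplane section by attaching $d_\nabla$ cells of dimension $n$. This section is affine of dimension $n-1$, so $b_n(U)\leq d_\nabla$. By Proposition \ref{prop:adj}, every canonical form on $\hat V$ is the residue of a logarithmic $n$-form on an embedded resolution, and logarithmic forms inject into $H^n(U,\C)$ \cite{De}. The last equality comes from the cohomology sequence of the pair $(\PP^n,V)$ and Poincar\'e duality on $U$.
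\end{proof}

\section{Polar curves and multiplicity}\label{sec:polar}

In this section we return to the germ $X:f=0$ and compare the two numbers
\begin{equation}\label{eq:gk}
\gamma=\dim\Oc/(f,f_1,\dots,f_{n-2},f_{n-1}),\qquad
\kappa=\dim\Oc/(f,f_1,\dots,f_{n-2},f_{11}).
\end{equation}
We first express $\gamma-\kappa$ in terms of the second fundamental form of $X$. We then bound it from below by intersection theory on a cover of the polar surface.

\subsection{The second fundamental form along an exceptional divisor}
Let $\Tc\subset\Oc_{\hat X}^{\,n}$ be the kernel of the surjection $(f_1,\dots,f_n):\Oc_{\hat X}^{\,n}\to\Oc_{\hat X}(-E)$. It coincides with the tangent bundle outside the exceptional locus, so its sections are rational vector fields on $\hat X$.

We call an exceptional prime divisor $D$ \emph{dicritical} if the morphism $(f_1:\dots:f_n)$ is generically finite on $D$. Let $u$ be an equation of such a divisor near a general point. Let $\rho=\rho_D$ be the least integer such that $u^\rho\Tc$ consists of logarithmic vector fields, that is, of regular vector fields tangent to $D$. If $h$ is a local generator of $\Oc_{\hat X}(-E)$, we consider the symmetric bilinear form
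$$Q=\frac{u^\rho}{h}\,\Hess(f)|_{\Tc}.$$
Up to a unit, it depends neither on $u$ and $h$ nor on the linear coordinates.

\begin{lem}\label{lem:Q}
At a general point of a dicritical divisor, $Q$ is regular and nonzero.
\end{lem}

\begin{proof}
We may assume that $h=f_n$. For $1\leq i\leq n-1$ set
$$y_i=-f_i/f_n,\qquad \xi_i=\partial_i+y_i\partial_n.$$
The $y_i$ are regular and the $\xi_i$ form a basis of $\Tc$. Applying $\xi_i$ to $f_j+y_jf_n=0$, we get
\begin{equation}\label{eq:Q}
u^\rho\xi_i(y_j)=-Q(\xi_i,\xi_j).
\end{equation}
Hence $Q$ is regular. Since $D$ is dicritical, the $\dd y_j$ span $\Omega^1_D$ at a general point. Every coordinate $x_l$ vanishes on $D$, so $\dd x_l/x_l$ has a nonzero residue along $D$. Thus, for any $l$, the forms $\dd y_j$ and $\dd x_l/x_l$ span $\Omega^1_{\hat X}(\log D)$ at a general point of $D$.

Assume that $Q$ vanishes along $D$. Given $i$, choose $l\leq n-1$ with $l\neq i$, which is possible because $n\geq 3$. The vector field $u^{\rho-1}\xi_i$ kills $\dd x_l/x_l$, and by \eqref{eq:Q} it takes regular values on the $\dd y_j$. So it is logarithmic for every $i$, which contradicts the minimality of $\rho$.
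\end{proof}

Now take general linear coordinates. By Bertini's theorem, $\hat\Gamma$ meets the exceptional locus transversally in finitely many points $z$. Each of them is a general point of a dicritical divisor, and both $f_{n-1}$ and $f_n$ generate $\Oc_{\hat X}(-E)$ at $z$. The vector $\partial_1$ lies in the fiber $\Tc_z$, and we claim that
\begin{equation}\label{eq:nonasymp}
Q_z(\partial_1,\partial_1)\neq 0.
\end{equation}
Indeed, consider the pairs formed by a general point $z\in D$ and a basis $v_1,\dots,v_n$ of $\C^n$ with $v_1,\dots,v_{n-2}\in\Tc_z$. They form an irreducible variety of dimension $\dim D+n^2-(n-2)=n^2$. By Lemma \ref{lem:Q}, the pairs with $Q_z(v_1,v_1)=0$ form a proper closed subset, which cannot dominate the $n^2$-dimensional variety of bases.

For such a point $z\in D$, we write $\rho_z=\rho_D$, and we let $k_z$ be the coefficient of $D$ in $E$. The functions $u$ and $y=y_1$ are local coordinates on $\hat\Sigma$ at $z$, and $\hat\Gamma$ is given by $y=0$. Along $\hat\Gamma$ we have $\xi_1=\partial_1$, so \eqref{eq:nonasymp} says that $f_{11}$ has order $k_z-\rho_z$ at $z$ on this curve. Since $\hat\Gamma$ is the normalization of $\Gamma$, it follows that $\kappa$ is finite and that
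\begin{equation}\label{eq:sumrho}
\gamma=\sum_zk_z,\qquad \gamma-\kappa=\sum_z\rho_z.
\end{equation}

A line in the direction $\partial_1$ through a point close to the polar curve meets $X$ again at a nearby point. The next lemma shows that $\rho_z$ measures the distance between the two points.

\begin{lem}\label{lem:root}
In the completed local ring of $\hat\Sigma$ at $z$, the equation $f(x_1+t,x_2,\dots,x_n)=0$ has a solution $t$ equal to $u^{\rho_z}y$ times a unit.
\end{lem}

\begin{proof}
Write $\rho=\rho_z$. The vector field $\zeta=u^\rho\xi_1$ is logarithmic near $z$, and $\rho\geq 0$ because $\zeta(x_1)=u^\rho$. For a regular function $\varphi$ we have
$$\xi_1(u^{-j\rho}\varphi)=u^{-(j+1)\rho}\bigl(\zeta(\varphi)-j\rho\,\varphi\,\zeta(u)/u\bigr).$$
By induction, $c_j=u^{j\rho}\xi_1^j(y)/(j+1)!$ is regular at $z$ for all $j\geq 1$. Moreover $c_1$ is a unit, by \eqref{eq:Q} and \eqref{eq:nonasymp}. Set $\psi(s)=y+c_1s+c_2s^2+\cdots$.

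The ring homomorphism $\exp(t\xi_1):\C(X)\to\C(X)[[t]]$ sends $x_1$ to $x_1+t$, fixes $x_2,\dots,x_{n-1}$, and sends $x_n$ to $x_n+\sum_{j\geq 0}\xi_1^j(y)t^{j+1}/(j+1)!$. We apply it to the relation $f(x)=0$ and put $t=u^\rho s$. This gives
$$f\bigl(x_1+u^\rho s,\,x_2,\dots,x_{n-1},\,x_n+u^\rho s\,\psi(s)\bigr)=0$$
in $\Oc_{\hat X,z}[[s]]$. As $y(z)=0$ and $c_1$ is a unit, $\psi$ has a root in the completed local ring which is $y$ times a unit. It remains to substitute this root for $s$ and to restrict to $\hat\Sigma$.
\end{proof}

\subsection{An inequality on the polar surface}

\begin{thm}\label{thm:polar}
For general linear coordinates, one has $\gamma\leq(m-1)(\gamma-\kappa)$.
\end{thm}

\begin{proof}
We work over a small analytic neighborhood of the origin. There $f$ is the product of a unit and of a Weierstrass polynomial $f^*$ of degree $m$ in $x_1$. On $\hat\Sigma$ we can write
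$$f^*(x_1+t,x_2,\dots,x_n)=t\,R(t),$$
where $R$ is monic of degree $m-1$ and $R(0)$ is $f_1$ times a unit. Let $\sigma:W\to\hat\Sigma$ be a finite surjective map, of degree $\delta$ say, from an irreducible normal surface on which
$$R(t)=(t-\tau_1)\cdots(t-\tau_{m-1})$$
with holomorphic functions $\tau_j$. We use Mumford's intersection pairing on $W$, which is negative definite on the divisors lying over the origin \cite{Mu}.

Write $\divi(\tau_j)=E_j+\Gamma_j$, where $E_j$ lies over the origin and no component of $\Gamma_j$ does. The divisor of $f_1$ on $\hat\Sigma$ is $E+\hat\Gamma$. Hence $\sum_jE_j=\sigma^*E$ and $\sum_j\Gamma_j=\sigma^*\hat\Gamma$. A principal divisor has degree zero on every compact curve, and therefore
\begin{equation}\label{eq:self}
-E_j^2=E_j\cdot\Gamma_j,\qquad -\Bigl(\sum_jE_j\Bigr)^2=\sigma^*E\cdot\sigma^*\hat\Gamma=\delta\gamma.
\end{equation}

The divisors $E_j$ and $\Gamma_j$ meet only above the points $z$. Let $w\in W$ lie above $z$. The completed local ring of $W$ at $w$ is a domain, so by Lemma \ref{lem:root} one of the roots, say $\tau_j$, is $u^{\rho_z}y$ times a unit there. The product of all the roots is $u^{k_z}y$ times a unit. Thus $\Gamma_i$ does not pass through $w$ for $i\neq j$, while near $w$ the divisors $\Gamma_j$ and $E_j$ are those of $y$ and $u^{\rho_z}$. Summing over $w$, and using the projection formula and \eqref{eq:sumrho}, we get
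\begin{equation}\label{eq:diag}
\sum_jE_j\cdot\Gamma_j=\delta\sum_z\rho_z=\delta(\gamma-\kappa).
\end{equation}
The Cauchy--Schwarz inequality gives $-(\sum_jE_j)^2\leq(m-1)\sum_j(-E_j^2)$. Together with \eqref{eq:self} and \eqref{eq:diag}, this proves the theorem.
\end{proof}

\begin{exmp}
If $f$ is homogeneous, then $\gamma=m(m-1)^{n-1}$ and $\kappa=m(m-1)^{n-2}(m-2)$. So equality holds in Theorem \ref{thm:polar}.
\end{exmp}

\section{Geometric genus from Frobenius powers}\label{sec:frob}

In this section we bound $p_g$ in terms of $\gamma$ and $\kappa$. In characteristic $p$, let $\af^{[p]}$ be the ideal generated by the $p$-th powers of the elements of $\af$. It is stable under all derivations, and we will see that it contains $f_{n-1}f^{p-1}$. The derivatives of this single element are enough to bound its colength.

\begin{lem}\label{lem:modp}
For arbitrarily large primes $p$, there are reductions of $f$ and $\af$ over a finite field of characteristic $p$ such that the colengths $\gamma$, $\kappa$ and $\dim\Oc/\af=p_g$ are unchanged, $\af$ contains $f,f_1,\dots,f_n$, and
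$$f^{p-1}\af\subset\af^{[p]}.$$
\end{lem}

\begin{proof}
This is well known, see \cite{Fe,Ta}, and we recall the argument. All the data, including $\pi:Y\to A$ and $\tilde X$, are defined over a finitely generated $\mathbb Z$-algebra. Over the closed points of a dense open subset of its spectrum, $Y$ and $\tilde X$ remain smooth. By generic flatness, we may also assume that the colengths, the inclusions of Proposition \ref{prop:adj} and the formula \eqref{eq:adj} are preserved.

Let $\mathsf C$ be the Cartier operator on rational $n$-forms \cite[\S 1.3]{BK}. It satisfies $\mathsf C(h^p\eta)=h\,\mathsf C(\eta)$, and it preserves the regular forms on any smooth model. Hence it preserves $\omega_Y(\tilde X)$, and so also $\af\cdot\dd x/f$. For $c\in\af$ and $h\in\Oc$, we obtain
$$\mathsf C(hcf^{p-1}\dd x)=f\,\mathsf C(hc\,\dd x/f)\in\af\,\dd x.$$
Write $cf^{p-1}=\sum_\alpha c_\alpha^px^\alpha$, where $0\leq\alpha_i<p$. For $h=\prod_ix_i^{p-1-\alpha_i}$, the left-hand side is $c_\alpha\dd x$. So every $c_\alpha$ lies in $\af$.
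\end{proof}

\begin{prop}\label{prop:count}
Let $\Oc$ be the local ring at the origin of affine $n$-space over a field of characteristic $p>2$. Let $f\in\Oc$ be singular at the origin, and assume that the numbers $\gamma$ and $\kappa$ in \eqref{eq:gk} are finite. Let $\bfr$ be an ideal which is stable under $\partial_1,\dots,\partial_n$ and contains $f^p,f_1^p,\dots,f_{n-2}^p$ and $f_{n-1}f^{p-1}$. Then
$$\dim\Oc/\bfr\leq\frac{3\gamma+\kappa}{4}\cdot\frac{p^n}{n!}+O(p^{n-1}),$$
where the implied constant depends only on $n$, $\gamma$ and $\kappa$.
\end{prop}

\begin{proof}
Set $N=p-1$, $g=f_{n-1}$ and $q=f_{11}/2$. The ring $B=\Oc/(f,f_1,\dots,f_{n-2})$ is Cohen--Macaulay of dimension one, with $\dim B/(g)=\gamma$ and $\dim B/(q)=\kappa$. By \cite[Lemma A.2.6]{Fu}, a square matrix over $B$ whose determinant is $g^iq^j$ times a unit has a cokernel of length $i\gamma+j\kappa$.

\smallskip
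(1) \emph{A filtration.} Consider the monomials
$$f^af_1^b\,\mathbf f^\beta,\qquad \mathbf f^\beta=f_2^{\beta_2}\cdots f_{n-2}^{\beta_{n-2}},$$
where $\beta$ is empty if $n=3$. We call $w=2a+b$ the weight and $(w,\beta)$ the index of such a monomial, and we order the indices lexicographically. We filter $\Oc/\bfr$ by the ideals generated by the monomials of index at least $(w,\beta)$. Multiplication by any of $f,f_1,\dots,f_{n-2}$ increases the index, and a monomial with an exponent larger than $N$ lies in $\bfr$. So the filtration is finite. Its graded piece of index $(w,\beta)$ is a $B$-module $G_{w,\beta}$, generated by the monomials of that index with all exponents at most $N$. We will bound its length by producing as many relations as generators.

\smallskip
(2) \emph{The relations.} Let $I_w$ be the ideal generated by the $f^af_1^b$ with $2a+b\geq w$. Then $\partial_1I_w\subset I_{w-1}$. Take integers $0\leq M,k\leq N$ and $\nu=(\nu_2,\dots,\nu_{n-1})$ with $|\nu|=N-M$. We have
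$$\partial^\nu(gf^N)\equiv\frac{N!}{M!}\,g\,f_2^{\nu_2}\cdots f_{n-1}^{\nu_{n-1}}f^M\pmod{f^{M+1}}.$$
Next, for any $h\in\Oc$,
$$\partial_1^k(hf^M)\equiv k!\,h\cdot\bigl(\text{coefficient of $t^k$ in }(f+tf_1+t^2q)^M\bigr)\pmod{I_{2M-k+1}},$$
because the terms containing a derivative of $h$ or of $q$ have weight greater than $2M-k$. All the factorials are invertible. Hence $\bfr+I_{2M-k+1}$ contains the element
\begin{equation}\label{eq:rel}
g\,f_2^{\nu_2}\cdots f_{n-1}^{\nu_{n-1}}\sum_{\substack{a+b+i=M\\ b+2i=k}}\frac{q^i}{a!\,b!\,i!}\,f^af_1^b,
\end{equation}
in which every monomial $f^af_1^b$ has weight $2M-k$.

\smallskip
(3) \emph{A first bound.} For a generator $f^af_1^b\mathbf f^\beta$ of $G_{w,\beta}$, set
$$j_a=\max(0,\,N-a-b-|\beta|).$$
Put $\nu_{n-1}=j_a$, and choose nonnegative integers $a_0\leq a$, $b_0\leq b$ and $\nu_i\leq\beta_i$, for $2\leq i\leq n-2$, such that $a_0+b_0+|\nu|=N$. Take \eqref{eq:rel} with $M=a_0+b_0$ and $k=b_0$, and multiply it by the complementary monomial. We get a relation in $G_{w,\beta}$ in which our generator has coefficient $g^{1+j_a}$, up to a nonzero constant, and in which all other generators that occur contain a higher power of $f$. These relations form a triangular matrix, so the length of $G_{w,\beta}$ is at most
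$$\ell_{w,\beta}=\gamma\sum_a(1+j_a).$$
Summing over the $p^{n-1}$ generators of all the graded pieces, we find
\begin{equation}\label{eq:first}
\sum_{w,\beta}\ell_{w,\beta}=\gamma\left(p^{n-1}+\binom{N+n-1}{n}\right)=\gamma\,\frac{p^n}{n!}+O(p^{n-1}).
\end{equation}

\smallskip
(4) \emph{A second bound when $w+|\beta|\leq N$.} Set
$$r=\lfloor w/2\rfloor,\qquad s=\lfloor(N-w-|\beta|)/2\rfloor.$$
The generators of $G_{w,\beta}$ are now the $f^af_1^{w-2a}\mathbf f^\beta$ with $0\leq a\leq r$, and $j_a=N-w-|\beta|+a$. For $0\leq c\leq r$, we use \eqref{eq:rel} with
$$M=w-c+s,\qquad k=w-2c+2s,\qquad \nu=(\beta,\,j_c-s).$$
These values are allowed, and $2M-k=w$. In the $c$-th relation, the $a$-th generator has the coefficient
$$g^{1+j_c-s}\,\frac{q^{s+a-c}}{a!\,(w-2a)!\,(s+a-c)!},$$
which is read as zero if $s+a<c$. The number $(s+a)!/(s+a-c)!$ is the value at $s+a$ of a monic polynomial of degree $c$. So Vandermonde's formula gives
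$$\det\left(\frac{1}{(s+a-c)!}\right)_{0\leq a,c\leq r}=\prod_{a=0}^r\frac{a!}{(s+a)!},$$
and this is nonzero modulo $p$ because $s+r\leq N$. The determinant of our $r+1$ relations is therefore a nonzero constant times $g^{\sum_c(1+j_c-s)}q^{(r+1)s}$. Hence the length of $G_{w,\beta}$ is at most
$$\ell_{w,\beta}-(r+1)s\,(\gamma-\kappa).$$

\smallskip
(5) \emph{Summation.} The sum of $w(N-w-|\beta|)$ over all $(w,\beta)$ with $w+|\beta|\leq N$ is the coefficient of $t^N$ in $t^2/(1-t)^{n+1}$. It follows that
$$\sum_{w+|\beta|\leq N}(r+1)s=\frac14\cdot\frac{p^n}{n!}+O(p^{n-1}).$$
We use the bound of (4) for these indices and the bound of (3) for the others. With \eqref{eq:first}, this gives $\dim\Oc/\bfr\leq\bigl(\gamma-\frac14(\gamma-\kappa)\bigr)p^n/n!+O(p^{n-1})$.
\end{proof}

\begin{thm}\label{thm:local}
An isolated hypersurface singularity of multiplicity $m$ in $\C^n$, $n\geq 3$, satisfies
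$$n!\,p_g\leq\Bigl(1-\frac{1}{4(m-1)}\Bigr)(\mu+\mu').$$
\end{thm}

\begin{proof}
Choose general linear coordinates, and reduce modulo $p$ as in Lemma \ref{lem:modp}. Proposition \ref{prop:count} applies to $\bfr=\af^{[p]}$. Since $\Oc$ is free of rank $p^n$ over its subring of $p$-th powers, we have $\dim\Oc/\bfr=p^n\dim\Oc/\af$. Letting $p$ tend to infinity, we obtain
$$n!\,p_g\leq\gamma-\tfrac14(\gamma-\kappa).$$
Now $\gamma-\kappa\geq\gamma/(m-1)$ by Theorem \ref{thm:polar}, and $\gamma=\mu+\mu'$ by Proposition \ref{prop:teissier}.
\end{proof}

\begin{exmp}
The double point $x^{2k}+y^{2k}+z^2=0$ has $p_g=k(k-1)/2$ and $\mu+\mu'=2k(2k-1)$. So $6p_g/(\mu+\mu')$ tends to $3/4$, and the number $4$ in Theorem \ref{thm:local} cannot be decreased. The hypothesis $n\geq 3$ is needed too: an ordinary multiple point of a plane curve has $2\delta=\mu+\mu'$.
\end{exmp}

\section{Degrees and dual varieties of singular hypersurfaces}\label{sec:global}

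In this section $V\subset\PP^n$, $n\geq 3$, is a hypersurface of degree $d\geq 2$ with at most isolated singularities, and $m\geq 2$ is an upper bound for the multiplicities of its points. We first apply Theorem \ref{thm:local} to the canonical system of $\hat V$, and then to the dual variety of $V$. Recall that $e=d-1$, and set $a_n=\binom n2+1$.

\subsection{A linear bound for the degree}

\begin{thm}\label{thm:main}
With the above notation, the following hold.
\begin{itemize}
\item[i)] $\displaystyle n!\,p_g(V)>de^{n-2}\Bigl(\frac{e}{4(m-1)}-a_n\Bigr)+\frac34\,d^\vee$.
\item[ii)] If $d>2(n^2-n+2)(m-1)$, then $p_g(V)>0$.
\item[iii)] If $d>2(n^2+n+2)(m-1)$, then the canonical map of $\hat V$ is birational onto its image. In particular $V$ is of general type.
\end{itemize}
\end{thm}

\begin{proof}
Set $\varepsilon=1/(4(m-1))$, so that $\varepsilon\leq 1/4$. By Theorem \ref{thm:local} and Proposition \ref{prop:global} i),
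$$n!\sum_Pp_g(P)\leq(1-\varepsilon)(de^{n-1}-d^\vee)\leq(1-\varepsilon)de^{n-1}-\tfrac34d^\vee.$$
For $j=0,1$ we also have
\begin{equation}\label{eq:binom}
n!\binom{d-1-j}{n}>de^{n-1}\Bigl(1-\frac{a_{n+j}}{e}\Bigr).
\end{equation}
Indeed, if $e<n+j$ the right-hand side is negative. Otherwise the left-hand side, divided by $de^{n-1}$, equals
$$\Bigl(1-\frac{1+j}{d}\Bigr)\prod_{i=1+j}^{n-1+j}\Bigl(1-\frac ie\Bigr)>1-\frac1e\Bigl(1+j+\sum_{i=1+j}^{n-1+j}i\Bigr)=1-\frac{a_{n+j}}{e}.$$
Inserting these two inequalities in \eqref{eq:count}, we get
$$n!\,h^0(\hat V,K-jH)>de^{n-2}(\varepsilon e-a_{n+j})+\tfrac34d^\vee.$$
For $j=0$ this is i). It also shows that $K-jH$ has a nonzero section as soon as $d>4a_{n+j}(m-1)$. This gives ii). It gives iii) as well, since $|K|$ then contains $|H|$ plus a fixed divisor.
\end{proof}

The hypersurfaces with the rational homology of $\PP^{n-1}$ are the higher dimensional analogues of rational cuspidal curves. The next result applies to them, and to all rational hypersurfaces with isolated singularities.

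\begin{cor}\label{cor:main}
Assume that $V$ is uniruled, for instance rational, or that $V$ has the Betti numbers of $\PP^{n-1}$. Then
$$d\leq 2(n^2-n+2)(m-1).$$
In particular, a normal rational or ruled surface in $\PP^3$ satisfies $d\leq 16(m-1)$.
\end{cor}

\begin{proof}
In both cases $p_g(V)=0$; in the second one this follows from Proposition \ref{prop:global} iii). Apply Theorem \ref{thm:main} ii).
\end{proof}

\begin{exmp}\label{ex:ruled}
For $m\geq 2$, the hypersurface
$$(x_0x_2-x_1^2)^m+x_2^{2m}+\dots+x_n^{2m}=0$$
has degree $2m$ and a single singular point, of multiplicity $m$. It is uniruled, because it is invariant under the maps $(x_0,x_1)\mapsto(x_0+2tx_1+t^2x_2,\,x_1+tx_2)$. Also, a nodal hypersurface of degree $n$ has $p_g(V)=0$ and $m=2$. So the constant in Theorem \ref{thm:main} ii) cannot be smaller than $n$.
\end{exmp}

\subsection{The degree of the dual variety}
We now bound the class from below. Theorem \ref{thm:main} says that either $p_g(V)$ or some multiplicity is large, and we will see that each of these forces $d^\vee$ to be large. For the first case we use the following form of Miyaoka's inequality.

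\begin{thm}\label{thm:miyaoka}
Let $D$ be a simple normal crossing divisor on a smooth complex projective surface $T$. Let $\Fc\subset\Omega^1_T(\log D)$ be a locally free subsheaf of rank two with effective determinant. Then $c_1(\Fc)^2\leq 3c_2(\Fc)$.
\end{thm}

\begin{proof}
See \cite[\S 4, in particular Remark 4.18]{Mi}.
\end{proof}

\begin{prop}\label{prop:miyaoka}
If $d\geq 3$, then $p_g(V)\leq d_\nabla\leq 5d^\vee+14e^{n-1}$.
\end{prop}

\begin{proof}
Choose general homogeneous coordinates, and write $F_i=\partial F/\partial x_i$. Let $S\subset\hat V$ be the smooth surface on which the sections $F_4,\dots,F_n$ of $H^\vee$ vanish, with $S=\hat V$ if $n=3$. Near the exceptional locus it is the surface $\hat\Sigma$ of Section \ref{sec:prelim}. If $S$ is not connected, we apply the argument below to each component and add up.

Set $L=H+H^\vee$. The sections $x_iF_i$ of $L$, for $0\leq i\leq n$, have no common zero on $\hat V$. Indeed, $\hat V$ maps to the variety of flags $(x,\xi)$ formed by a point and a hyperplane through it, which is homogeneous of dimension $2n-1$. The locus where all the $x_i\xi_i$ vanish has dimension $n-1$, so a general translate of it misses the image of $\hat V$, by Kleiman's transversality theorem. For the same reason no $x_i$ vanishes on a component of $S$, or at a singular point of $V$.

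Let $\Lambda=\{\lambda\in\C^4:\lambda_0+\dots+\lambda_3=0\}$. By Euler's relation, $(x_0F_0,\dots,x_3F_3)$ defines a subbundle $\Oc_S(-L)\subset\Lambda\otimes\Oc_S$. The quotient $\Gc$ has rank two, with $c_1(\Gc)=L$ and $c_2(\Gc)=L^2$.

Let $\phi:T\to S$ be a generically finite morphism from a smooth projective surface such that $\phi^*Z=2Z'$ for a divisor $Z'$. To obtain it, adjoin square roots of finitely many local equations of $Z$ and resolve. We may assume that the preimage of $Z\cup\{x_0x_1x_2x_3=0\}$ is a simple normal crossing divisor $D$. Since $\sum_{i\leq 3}F_i\,\dd x_i=0$ on $S$, the map $\lambda\mapsto\sum_i\lambda_i\,\dd x_i/x_i$ induces a morphism
$$\phi^*\Gc\to\Omega^1_T(\log D).$$
It is injective, because $x_0,\dots,x_3$ have no common zero on $S$ and $H^2>0$ there, so that they define a generically finite map to $\PP^3$.

We claim that the image lies in $\Omega^1_T(\log D)(-\phi^*Z)$. Near $\phi^*Z_P$, it is generated by differentials of functions vanishing at $P$. Such a function is locally a product $vh$, where $v$ is an equation of $\phi^*Z$, and $\dd(vh)=v(\dd h+h\,\dd v/v)$. This proves the claim.

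Therefore $\Fc=\phi^*\Gc\otimes\Oc_T(Z')$ is a subsheaf of $\Omega^1_T(\log D)$, with effective determinant $\phi^*(L+Z)$. Theorem \ref{thm:miyaoka} gives, with intersection numbers taken on $S$,
$$(L+Z)^2\leq 3\bigl(L^2+\tfrac12L\cdot Z+\tfrac14Z^2\bigr),\qquad\text{that is,}\qquad 2L\cdot Z+Z^2\leq 8L^2.$$
By Proposition \ref{prop:teissier},
$$2L\cdot Z+Z^2=\sum_P\bigl(2\mu_P^{(n-1)}+\mu_P^{(n-2)}-\mu_P^{(n-3)}\bigr)\geq 2\sum_P\mu'_P.$$
Since $e\geq 2$, we have $L^2=d^\vee+2de^{n-2}+de^{n-3}\leq d^\vee+\frac{15}{4}e^{n-1}$. Hence $\sum_P\mu'_P\leq 4d^\vee+15e^{n-1}$. We conclude by Proposition \ref{prop:global}, which gives
$$p_g(V)\leq d_\nabla=d^\vee-e^{n-1}+\sum_P\mu'_P.$$
\end{proof}

The second case is elementary. The next lemma is a counterpart, for the class, of Huh's inequality for the polar degree \cite[Theorem 1]{Huh}.

\begin{lem}\label{lem:point}
If $V$ is not a cone and $P$ is a singular point of multiplicity $m_P$, then $d^\vee\geq(m_P-1)^{n-1}$.
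\end{lem}

\begin{proof}
Take $P=(1:0:\dots:0)$. The derivative $F_0$ does not vanish identically on $V$, since $V$ is not a cone. By Euler's relation, $x_0F_0=-\sum_{i\geq 1}x_iF_i$ on $V$. So $F_0$ gives a nonzero section of $H^\vee-Z_P$. As $H^\vee$ is nef, Proposition \ref{prop:teissier} yields
$$d^\vee\geq Z_P\cdot(H^\vee)^{n-2}\geq\mu'_P\geq(m_P-1)^{n-1}.$$
\end{proof}

\begin{thm}\label{thm:class}
For each $n\geq 3$ there is a constant $c_n>0$ such that, if $V$ is not a cone, its dual variety is a hypersurface of degree
$$d^\vee\geq c_n\,\frac{d^n}{m}.$$
In particular $d^\vee\geq c_nd^{n-1}$.
\end{thm}

\begin{proof}
If $V$ is smooth, then $d^\vee=de^{n-1}$ and the claim is clear. So we assume that $V$ is singular, which forces $d\geq 3$, and that $m$ is the largest multiplicity. Theorem \ref{thm:main} i) and Proposition \ref{prop:miyaoka} give
\begin{equation}\label{eq:key}
\frac{e}{4(m-1)}<a_n+n!\Bigl(14+\frac{5d^\vee}{e^{n-1}}\Bigr)\leq n!\Bigl(15+\frac{5d^\vee}{e^{n-1}}\Bigr).
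\end{equation}
If $d^\vee\leq e^{n-1}$, it follows that $m-1>e/(80\,n!)$, and Lemma \ref{lem:point} shows that
$$\frac{d^\vee}{e^{n-1}}\geq(80\,n!)^{1-n}.$$
This inequality is obvious if $d^\vee>e^{n-1}$, so it always holds. Using it to bound the term $15$ in \eqref{eq:key}, we obtain
$$\frac{e^n}{4(m-1)}<n!\bigl(15(80\,n!)^{n-1}+5\bigr)\,d^\vee,$$
and the theorem follows since $e\geq d/2$.
\end{proof}

The orders of magnitude in Theorems \ref{thm:main} and \ref{thm:class} cannot be improved, as the next example shows.

\begin{exmp}\leavevmode
\begin{itemize}
\item[i)] Let $d=km$ with $k,m\geq 2$. Let $G$ be a general form of degree $m$ in $n$ variables, and let $q_1,\dots,q_n$ be general forms of degree $k$ on $\PP^n$. The singularities of $V:G(q_1,\dots,q_n)=0$ are $k^n$ ordinary points of multiplicity $m$. By Proposition \ref{prop:global},
$$p_g(V)\leq d_\nabla\leq n\,\frac{d^n}{m}\qquad\text{and}\qquad d^\vee\leq(n-1)\frac{d^n}{m}.$$
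\item[ii)] For $d\geq 3$, the rational hypersurface $x_0x_1^{d-1}+x_2^d+\dots+x_n^d=0$ has one singular point, with $\mu=(d-2)e^{n-1}$ and $\mu'=(d-2)e^{n-2}$. Its class is $de^{n-2}$.
\end{itemize}
\end{exmp}

\begin{rem}
If $p_g(V)=0$, then \eqref{eq:count}, \eqref{eq:binom} and Theorem \ref{thm:local} give
$$d^\vee\leq de^{n-1}-n!\binom{d-1}{n}<a_nde^{n-2}.$$
For $n=2$ the middle term is $2(d-1)$, the bound for rational plane curves recalled in the introduction. For $n\geq 3$, Theorem \ref{thm:class} supplies a matching lower bound: the class of every rational hypersurface with isolated singularities, other than a cone, lies between $c_nd^{n-1}$ and $a_nd^{n-1}$.
\end{rem}

We end with two questions. Can the constants in Theorem \ref{thm:main} be taken linear in $n$, as Example \ref{ex:ruled} would allow? And does the theorem extend to all normal hypersurfaces? For $n=3$ these are exactly the surfaces treated here.

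\end{document}
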